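\documentclass[10pt,a4paper]{smfart}

\usepackage[francais,english]{babel}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{smfthm}

\newtheorem{property}{Property}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\dv}{\operatorname{div}}

\title[Zero-cycles on intersections of two quadrics]{Infinitely many classes of
zero-cycles on certain intersections of two quadrics over $\mathbb{C}(x,y)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\alttitle{Une infinit\'e de classes de z\'ero-cycles sur certaines intersections
de deux quadriques sur $\mathbb{C}(x,y)$}

\begin{document}

\begin{abstract}
Let $K$ be a function field in at least two variables over an algebraically
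closed field of characteristic zero, for instance $\mathbb{C}(x,y)$. We
construct a smooth intersection of two quadrics $X\subset\PP^5_K$ whose rational
points have infinitely many distinct classes in $\CH_0(X)$. Thus neither the
Chow group of zero-cycles of degree zero nor the set of $R$-equivalence classes
of a geometrically rational variety over $K$ need be finite.
\end{abstract}

\begin{altabstract}
Soit $K$ un corps de fonctions d'au moins deux variables sur un corps
alg\'ebriquement clos de caract\'eristique nulle, par exemple $\mathbb{C}(x,y)$.
On construit une intersection lisse de deux quadriques $X\subset\PP^5_K$ dont
les points rationnels ont une infinit\'e de classes distinctes dans $\CH_0(X)$.
Le groupe de Chow des z\'ero-cycles de degr\'e z\'ero et l'ensemble des classes
de $R$-\'equivalence d'une $K$-vari\'et\'e g\'eom\'etriquement rationnelle
peuvent donc \^etre infinis.
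\end{altabstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a field $K$, geometrically
rationally connected. Two invariants are attached to it: the set $X(K)/R$ of
$R$-equivalence classes of rational points, and the group
$A_0(X)\subset\CH_0(X)$ of classes of zero-cycles of degree zero. Both are
trivial when $K$ is algebraically closed, and $A_0(X)$ always has finite
exponent. A basic question is whether they are finite when $K$ is a local field,
a global field, or the function field of a complex variety of small dimension
(see \cite{CT11} for a survey of these problems). We answer it negatively for
function fields of surfaces. We give an explicit smooth intersection of two
quadrics in $\PP^5$ over $\mathbb{C}(x,y)$ for which both invariants are
infinite (theorem \ref{main-rational}), and we deduce the same statement over
every function field in at least two variables over $\mathbb{C}$ (theorem
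\ref{main-general}). To our knowledge, no rationally connected variety over the
function field of a complex surface was known to have an infinite group $A_0$.

\bigskip

Most earlier results go in the direction of finiteness. Over local fields and
number fields, $A_0(X)$ is finite for geometrically rational surfaces, by work
of Bloch \cite{Bl81} and Colliot-Th\'el\`ene \cite{CT83}. Finiteness theorems
for quadric bundles and intersections of two quadrics over such fields are due
to Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk} and to Parimala and Suresh
\cite{PS}. Koll\'ar proved that $X(K)/R$ is finite over local fields
\cite{Ko99}, and that it can be infinite over $\Q(t)$ \cite{Ko04}. Over the
function field of a complex surface, Colliot-Th\'el\`ene, Gille and Parimala
\cite{CGP} proved that $G(K)/R$ is finite for every connected linear group $G$
without factor of type $E_8$.

On the other hand, Schoen \cite{Sch02}, using the method of Bloch and Esnault
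\cite{BE}, found a threefold over $\Qb$ whose Chow group of $1$-cycles is
infinite modulo a prime. This was extended by Totaro \cite{To16} and Scavia
\cite{Sca}, among others. Their threefolds carry holomorphic $3$-forms. Their
cycles come from isogenies, as in Nori's work \cite{No89}; those of Schoen lie
in the special fibres of a Kuga--Sato variety. We take from these papers the
idea of using the infinitely many isogenies of an elliptic curve.

\bigskip

Our variety is birational to a bundle of quadric surfaces over $\PP^1_K$, which
is governed by a quaternion algebra $D$ on a rational threefold. This threefold
carries a pencil of surfaces which dominate Kummer surfaces of products of two
elliptic curves. For infinitely many members of the pencil the two curves are
isogenous, and the graph of the isogeny splits $D$. Each such member yields a
zero-cycle on $X$. The equations are given in section \ref{varieties}, and the
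isogenies are studied in section \ref{isogenies}.

One difficulty is to tell these cycles apart, since the Brauer group of $X$ sees
only a finite quotient of $A_0(X)$. In section \ref{invariants} we attach a
homomorphism $\CH_0(X)\to\Z/2$ to each extension to $\Qb$ of the $3$-adic
valuation. Taken one at a time, these are local invariants of the kind found by
Parimala and Suresh \cite{PS} over $p$-adic fields. The point here is to use all
of them together.

A second difficulty is that the special members of the pencil do not directly
give cycles with nonzero invariants. They give representations of certain
polynomials as reduced norms. Section \ref{points} extracts from these
representations first zero-cycles, and then rational points.

The theorems are stated and proved in section \ref{theorems}.

\section{The varieties}
\label{varieties}

\subsection{Notation}
\label{notation}

From now on $K=\Qb(x,y)$ and $F=K(t)$, where $x,y,t$ are indeterminates. Every
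element of $\Qb$, and in particular $-1$, is a square in these fields. We write
$f\sim f'$ when $f/f'$ is a nonzero square in the field under consideration.

Define elements of $K$ by
$$
G=x+\frac1x+\frac43,\qquad h=Gy^2,\qquad
\kappa=2\Bigl(\frac{1+h}{1-h}\Bigr)^2 .
$$
Then $x$ and $\kappa$ are algebraically independent over $\Qb$. Since
$\kappa-2=8h/(1-h)^2$, we have
\begin{equation}
\label{squares}
\kappa\sim1,\qquad \kappa-2\sim G .
\end{equation}
Define polynomials in $K[t]$ by
$$
b=t^2-1,\qquad \varphi=t+\frac{b}{\kappa},\qquad
R=\bigl((t+\kappa)^2-1\bigr)\bigl(t^2+\kappa t-1-76\kappa\bigr).
$$
Put $(e_1,e_2,e_3)=(1,-1,76)$ and $g(T)=(T-e_1)(T-e_2)(T-e_3)$. For
$\gamma\in\Qb$, the polynomial $\kappa(\varphi-\gamma)=t^2+\kappa
t-1-\gamma\kappa$ has discriminant $\kappa^2+4\gamma\kappa+4\neq0$. For
$\gamma=\pm1$ it factors as $(t\mp1)(t\pm1+\kappa)$. It follows that
\begin{equation}
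\label{gphi}
\kappa^3g(\varphi)=bR,
\end{equation}
and that $bR$ is separable of degree $6$.

Let $D$ be the quaternion algebra $(x,b)$ over $F$. Its reduced norm is the form
$n_D=\langle1,-x,-b,xb\rangle$.

\subsection{The intersection of two quadrics}

The polynomial $R$ begins with $t^4+3\kappa t^3$, so we can write
$$
R=\Bigl(t^2+\frac{3\kappa}{2}t\Bigr)^2-N(t),\qquad N(t)=n_0+n_1t+n_2t^2 .
$$
Let $X\subset\PP^5_K$ be defined by $Q_0=Q_1=0$, where
\begin{align*}
Q_0&=2w_0w_2+w_3^2+3\kappa w_2w_3+n_0w_1^2+n_1w_1w_2+n_2w_2^2+x(w_4^2+w_5^2),\\
Q_1&=-2w_0w_1+2w_2w_3+2xw_4w_5 .
\end{align*}
These equations have coefficients in $\Q(x,y)$, and $X$ contains the point
$(1:0:\dots:0)$.

The only term of $Q_0+tQ_1$ which involves $w_0$ is $2w_0(w_2-tw_1)$. Setting
$w_2=tw_1$, we obtain a quadratic form in four variables over $K[t]$:
\begin{equation}
\label{defq}
q=w_3^2+(2t^2+3\kappa t)w_1w_3+N(t)w_1^2+x(w_4^2+2tw_4w_5+w_5^2).
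\end{equation}
Completing the squares gives an isomorphism over $K[t]$
\begin{equation}
\label{diagq}
q\simeq\langle1,-R,x,-xb\rangle .
\end{equation}
Hence $\det(Q_0+tQ_1)=-\det q=-x^2bR$ is separable of degree $6$. By
\cite{Reid}, proposition 2.1, $X$ is a smooth threefold. It becomes rational
over $\overline K$, by projection from a line.

\subsection{The quadric bundle}
\label{bundle}

Formula \eqref{defq} defines a quadratic form on the bundle
$\mathcal{O}(-1)\oplus\mathcal{O}^3$ over $\PP^1_K$, with values in
$\mathcal{O}(1)$; the first summand corresponds to $w_1$. Let
$\pi:Y\to\PP^1_K$ be the associated bundle of quadric surfaces. The determinant
is a section of $\mathcal{O}(6)$ with six simple zeros. A singular point of $Y$
would give a multiple zero, so $Y$ is smooth.

The varieties $X$ and $Y$ are birational over $K$. Indeed, on the open set
$w_1\neq0$ put $t=w_2/w_1$. The equation $Q_1=0$ determines $w_0$, and the
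remaining equation $Q_0+tQ_1=0$ is $q=0$.

We call a monic irreducible polynomial $P\in K[t]$ \emph{soluble} if $q$ has a
nontrivial zero over $K[t]/(P)$. The factors of $bR$ are soluble, because $q$ is
degenerate modulo these. We call $f\in F^*$ \emph{admissible} if every $P$ at
which $f$ has odd valuation is soluble. The admissible elements form a subgroup
of $F^*$. It contains the nonzero values of $q$ on $F^4$: if $P$ is not soluble,
the $P$-adic valuation of $q(w)$ is twice the minimum of the valuations of the
coordinates of $w$.

\subsection{Two facts about zero-cycles}

We shall use the following standard properties of $\CH_0$.

\begin{property}
\label{birational}
For every extension $K'/K$ there is an isomorphism
$\CH_0(Y_{K'})\simeq\CH_0(X_{K'})$ which sends the class of each point of $Y(K)$
to the class of a point of $X(K)$.
\end{property}

By Hironaka's theorem, a sequence of blow-ups $Z\to Y$ along smooth centres
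admits a birational morphism to $X$. The map $Z(K)\to Y(K)$ is surjective.
Moreover a birational morphism of smooth projective varieties induces an
isomorphism on $\CH_0$ (\cite{CTC}, \S6, or \cite{Ful}, example 16.1.11).

\begin{property}
\label{specialisation}
Let $K'$ and $K''$ be extensions of $K$, and suppose that there is a $K$-place
from $K''$ to $K'$. A zero-cycle on $Y$ which is rationally equivalent to zero
over $K''$ is rationally equivalent to zero over $K'$.
\end{property}

The cycle becomes trivial over a finitely generated subextension of $K''$, which
is the function field of a smooth projective $K$-variety $W$. The place gives a
$K'$-point of $W$, and one specialises at this point (\cite{Ful}, \S20.3).

\section{Isogenies}
\label{isogenies}

\subsection{The numbers $c_H$}

Let $c_0=-2/3$, and let $E$ be the elliptic curve $\eta^2=(\xi-c_0)(\xi^2-1)$
over $\Q$. The letter $H$ always denotes a subgroup of $E(\Qb)$ of prime order
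$r\geq7$.

The isogeny $E\to E/H$ is bijective on points of order $2$. There is a unique
function $\xi_H$ on $E/H$, with a double pole at the origin and no other pole,
which takes the values $1$ and $-1$ at the images of $(1,0)$ and $(-1,0)$. Let
$c_H\in\Qb$ be its value at the image of $(c_0,0)$, and put
$$
\gamma_H=2c_H^2-1 .
$$
We have $\sigma(c_H)=c_{\sigma H}$ for $\sigma\in\Gal(\Qb/\Q)$. The pull-back of
$\xi_H$ to $E$ is even, so it is a nonconstant rational function $\rho_H(\xi)$.

\begin{lemm}
\label{velu}
In $\Qb(\xi)$ we have $\rho_H-1\sim\xi-1$, $\rho_H+1\sim\xi+1$ and
$\rho_H-c_H\sim\xi-c_0$.
\end{lemm}

\begin{proof}
Let $T$ be a point of order $2$ of $E$. The function $\rho_H(\xi)-\rho_H(\xi(T))$
has divisor $2\sum_{p\in H}\bigl((T+p)-(p)\bigr)$ on $E$. It is therefore a
constant multiple of
$$
\bigl(\xi-\xi(T)\bigr)\prod_{p\in(H\setminus\{0\})/\pm1}
\Bigl(\frac{\xi-\xi(T+p)}{\xi-\xi(p)}\Bigr)^2 .
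$$
\end{proof}

\subsection{Valuations above $3$ and $5$}

Let $v$ be a valuation of $\Qb$ above $p\in\{3,5\}$, normalised by $v(p)=1$. The
Legendre parameter $(1-c_0)/2=5/6$ is not a unit at $v$, so $v(j(E))<0$. Over
$\Qb_p$ the curve $E$ is thus a Tate curve $\mathbb{G}_m/q_E^{\Z}$, and over
$\Q_p$ it is a twist of this curve by a character of order at most $2$
(\cite{Sil94}, V.3 and V.5). We say that $H$ is \emph{toric at $v$} if it
corresponds to $\mu_r$. For each $r$, exactly one subgroup of order $r$ is toric
at $v$.

\begin{lemm}
\label{tate}
\begin{enumerate}
\item If $v$ lies above $3$, then $v(c_H)<0$, and so $v(\gamma_H)<0$. In
particular $c_H\neq0$ and $\gamma_H\notin\{e_1,e_2,e_3\}$.
\item If $v$ lies above $5$, then $v(\gamma_H-1)=r$ if $H$ is toric at $v$, and
$v(\gamma_H-1)=1/r$ otherwise.
\item For any $H$ and $H'$, the ramification indices of $\Q(c_H,c_{H'})$ above
$5$ are odd.
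\end{enumerate}
\end{lemm}

\begin{proof}
On a Tate curve with parameter $q_E$, let $T_0$ and $T_\pm$ be the classes of
$-1$ and $\pm\sqrt{q_E}$. Their abscissae in Tate's model are $-1/4+O(q_E)$ and
$\pm2\sqrt{q_E}+O(q_E)$. As $p$ is odd, any Weierstrass abscissa $\xi$ satisfies
$$
v\Bigl(\frac{\xi(T_+)-\xi(T_-)}{\xi(T_+)-\xi(T_0)}\Bigr)=\frac{v(q_E)}{2}.
$$
So $T_0$ is the point of order $2$ whose abscissa is far from the two others.
The quotient $E/H$ is a Tate curve with parameter $q_E^r$ if $H$ is toric, and
with parameter an $r$-th root of $q_E$ otherwise. In both cases the isogeny
sends $T_0$ to the corresponding point of $E/H$.

For $p=3$ we have $T_0=(c_0,0)$. Hence $v\bigl(2/(1-c_H)\bigr)>0$, which gives
(1). For $p=5$ we have $T_0=(-1,0)$ and $v(q_E)/2=v(1-c_0)=1$. Hence
$v(c_H-1)$ is $r$ or $1/r$ according as $H$ is toric or not, and $c_H+1$ is a
unit. This gives (2), since $\gamma_H-1=2(c_H-1)(c_H+1)$.

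Finally, as $r\neq5$, an inertia group at $5$ acts on $E[r]$ by matrices which
are unipotent up to sign and preserve $\mu_r$. It therefore permutes the
subgroups of order $r$ through a group of order $1$ or $r$, whence (3).
\end{proof}

\subsection{Splitting of the quaternion algebra}

The next statement is an explicit instance of the relation between isogenies and
Brauer classes on Kummer surfaces, for which see \cite{SZ}.

\begin{prop}
\label{splitting}
Let $P$ be an irreducible factor of $\varphi-\gamma_H$ in $K[t]$, and let
$M=K[t]/(P)$. Then $b\neq0$ in $M$, and the algebra $(x,b)$ is split over $M$.
\end{prop}

\begin{proof}
Write $c=c_H$ and $\gamma=\gamma_H$. Since $\varphi(\pm1)=\pm1\neq\gamma$, we
have $b\neq0$ in $M$. The relation $\varphi=\gamma$ gives
$$
\kappa=\frac{b}{\gamma-t},\qquad \kappa-2=\frac{(t+1)^2-4c^2}{\gamma-t}
$$
in $M$. By \eqref{squares}, $G\sim b\bigl((t+1)^2-4c^2\bigr)$. Put
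$\zeta=2c/(t+1)\in M$. Then $b=4c(c-\zeta)/\zeta^2$ and
$(t+1)^2-4c^2=4c^2(1-\zeta^2)/\zeta^2$. So in $M$ we have
\begin{equation}
\label{kummer}
b\sim\zeta-c,\qquad G\sim(\zeta-c)(\zeta^2-1).
\end{equation}
The subfield $\Qb(x,\zeta)$ of $M$ contains $\kappa$, so $x$ and $\zeta$ are
algebraically independent.

Let $\rho=\rho_H\bigl((x+x^{-1})/2\bigr)\in\Qb(x)$. We have
$(x+x^{-1})/2\mp1=(x\mp1)^2/2x$ and $(x+x^{-1})/2-c_0=G/2$. By lemma \ref{velu},
$$
\rho-1\sim\rho+1\sim x,\qquad \rho-c\sim G\qquad\text{in }\Qb(x).
$$
We claim that the following equality holds in $\Br\Qb(x,\zeta)$:
\begin{equation}
\label{symbols}
\bigl(\zeta-\rho,\;G(\zeta-c)(\zeta^2-1)\bigr)=(G,\zeta-c)+(x,\zeta^2-1).
\end{equation}
Compare residues on the affine $\zeta$-line over $\Qb(x)$. At $\zeta=\rho$ the
left side has residue $G(\rho-c)(\rho^2-1)\sim1$. Both sides have residue $G$ at
$\zeta=c$ and residue $x$ at $\zeta=\pm1$, and there are no other residues. By
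Faddeev's exact sequence the difference comes from $\Br\Qb(x)$, which is zero by
Tsen's theorem (\cite{GS}, 6.4 and 6.2). This proves the claim.

Now restrict \eqref{symbols} to $M$ and use \eqref{kummer}. The left side
vanishes. The class $(G,\zeta-c)$ comes from $\Br\Qb(\zeta)=0$. Hence
$(x,\zeta^2-1)=0$ in $\Br M$. Since $(x,G)$ comes from $\Br\Qb(x)=0$, we get
$(x,b)=(x,\zeta-c)=(x,G)+(x,\zeta^2-1)=0$.
\end{proof}

\subsection{The sign functions}
\label{signs}

Let $\Omega$ be the set of valuations of $\Qb$ above $3$. For each $H$ we choose
square roots $s_1,s_2,s_3\in\Qb$ of $\gamma_H-e_1$, $\gamma_H-e_2$,
$\gamma_H-e_3$, and we put $\theta_H=s_1/s_3$. By lemma \ref{tate},
$$
\theta_H^2=\frac{\gamma_H-1}{\gamma_H-76}
$$
is congruent to $1$ at every $v\in\Omega$. We can therefore define a function
$\chi_H:\Omega\to\Z/2$ by
$$
\theta_H\equiv(-1)^{\chi_H(v)}\quad\text{at }v .
$$

\begin{prop}
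\label{many-signs}
There are infinitely many distinct functions $\chi_H$.
\end{prop}

\begin{lemm}
\label{same-sign}
If $\chi_H=\chi_{H'}$, then $H$ and $H'$ are toric at the same valuations above
$5$.
\end{lemm}

\begin{proof}
The number $\theta=\theta_H/\theta_{H'}$ is congruent to $1$ at every
$v\in\Omega$. The same is then true of its conjugates, so $-\theta$ is not one
of them. Since $\theta^2\in\Q(c_H,c_{H'})$, it follows that
$\theta\in\Q(c_H,c_{H'})$. Let $v$ lie above $5$. By lemma \ref{tate}(3),
$v(\theta)$ has odd denominator.

Now $\gamma_H-76=(\gamma_H-1)-75$ and $v(75)=2$. By lemma \ref{tate}(2),
$v(\theta_H)=(r-2)/2$ if $H$ is toric at $v$, and $v(\theta_H)=0$ otherwise.
The same holds for $H'$. If exactly one of $H$ and $H'$ were toric at $v$, the
denominator of $v(\theta)$ would be $2$.
\end{proof}

\begin{proof}[Proof of proposition \ref{many-signs}]
Fix a valuation $v_0$ above $5$, and for each prime $r\geq7$ let $H_r$ be the
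subgroup of order $r$ which is toric at $v_0$. For $\sigma\in\Gal(\Qb/\Q)$, the
subgroup of order $r$ which is toric at $v_0\circ\sigma^{-1}$ is $\sigma H_r$.
So $\sigma H_r=H_r$ if and only if $H_r$ is toric at $v_0\circ\sigma^{-1}$.

Suppose that infinitely many $H_r$ have the same sign function. By lemma
\ref{same-sign} they have the same stabiliser in $\Gal(\Qb/\Q)$, so they are all
defined over one number field. The curves $E/H_r$ are pairwise non-isomorphic,
because $v_0(j(E/H_r))=r\,v_0(j(E))$. But an isogeny class of elliptic curves
over a number field contains only finitely many isomorphism classes, by
Shafarevich's theorem (\cite{Sil86}, IX.6.2). This is a contradiction.
\end{proof}

\section{Invariants of zero-cycles}
\label{invariants}

\subsection{The fields $L_v$}

The use of degenerate elliptic curves to show that a symbol does not vanish goes
back to Gabber's appendix to \cite{CT02}. Here the degeneration is $3$-adic.

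Fix real numbers $\alpha,\beta,\delta$ such that $1,\alpha,\beta,\delta$ are
linearly independent over $\Q$ and
$$
0<\alpha<1,\qquad 0<2\beta<\delta<1 .
$$
Let $v\in\Omega$, and let $A,B,C$ be indeterminates. Extend $v$ to a valuation
$\nu$ of $\Qb(A,B,C)$ by
$$
\nu\Bigl(\sum a_{ijk}A^iB^jC^k\Bigr)
=\min\bigl(v(a_{ijk})+i\alpha+j\beta+k\delta\bigr),
$$
and let $L_v$ be the completion. The minimum is attained by a single term. Hence
every element of $L_v^*$ is the product of a constant in $\Qb^*$, a monomial
$A^iB^jC^k$ with uniquely determined $i,j,k\in\Z$, and a principal unit (a unit
congruent to $1$). Principal units are squares, since the residue characteristic
is $3$. So an element is a square if and only if $i,j,k$ are even. We define a
homomorphism
$$
\varepsilon_v:L_v^*\to\Z/2
$$
by taking the exponent $k$ of $C$ modulo $2$.

\begin{prop}
\label{embedding}
There is a $\Qb$-embedding $F\to L_v$ such that $x=A$, $t=1+B$, $\varphi=1+C$
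and $\nu(y)=1/2$. It has the following properties.
\begin{enumerate}
\item If $K'\subset L_v$ is algebraic over $K$, then $\varepsilon_v$ vanishes on
${K'}^*$.
\item The element $g(\varphi)$ is a square in $L_v$, and $q\simeq n_D$ over
$L_v$.
\item The form $n_D$ is anisotropic over $L_v$, and $\varepsilon_v$ vanishes on
its nonzero values.
\end{enumerate}
\end{prop}

\begin{proof}
The required values of $t$ and $\varphi$ force $\kappa=b/(\varphi-t)$ to be sent
to
$$
\kappa_v=-\frac{2+B}{1-C/B},
$$
which is a unit congruent to $-2$. So $\kappa_v/2=\iota^2$ for a unit $\iota$
which is not congruent to $\pm1$. Then $h_v=(\iota-1)/(\iota+1)$ is a unit, and
$\kappa_v=2\bigl((1+h_v)/(1-h_v)\bigr)^2$. Since $\alpha<1$, the element
$G_v=A+A^{-1}+4/3$ is $4/3$ times a principal unit. Hence $h_v/G_v$ has a square
root $y_v$, of valuation $1/2$. The field $\Qb(A,y_v,1+B)$ contains $\kappa_v$,
and therefore $C$. Its three generators are thus algebraically independent, and
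$(x,y,t)\mapsto(A,y_v,1+B)$ is the embedding we want.

We have $\kappa+2=-(B+2C/B)/(1-C/B)$. This has valuation $\beta$, because
$\delta>2\beta$. If some $f\in{K'}^*$ had a nonzero exponent of $C$, the
valuations of $x$, $\kappa+2$ and $f$ would be linearly independent over $\Q$
modulo $\Q$. These three elements would then be algebraically independent over
$\Qb$, whereas $K'$ has transcendence degree $2$. This proves (1).

As $\delta<1=v(75)$, the element $g(\varphi)=C(2+C)(C-75)$ is $2C^2$ times a
principal unit, so it is a square. By \eqref{squares} and \eqref{gphi} we get
$R\sim b$ in $L_v$, and (2) follows from \eqref{diagq}.

The coefficients of $n_D$ have valuations $0,\alpha,\beta,\alpha+\beta$. These
are distinct modulo $2\nu(L_v^*)$, so the nonzero terms of
$z_0^2-xz_1^2-bz_2^2+xbz_3^2$ have distinct valuations. In each of them the
exponent of $C$ is even. This proves (3).
\end{proof}

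We fix such an embedding for each $v$. Note that $q$ is anisotropic over $F$,
and that $\varepsilon_v$ vanishes on its nonzero values.

\subsection{The homomorphisms $I_v$}

Let $K'$ be a finite extension of $K$ contained in $L_v$. Then $K'(t)$ is a
subfield of $L_v$. For a zero-cycle $z$ on $Y_{K'}$, let $f_z\in K'(t)^*$ be a
function whose divisor on the affine line is the restriction of $\pi_*z$. It is
unique up to ${K'}^*$, so by proposition \ref{embedding}(1) we may put
$$
I_v(z)=\varepsilon_v(f_z)\in\Z/2 .
$$
The passage from $z$ to $f_z$ is the one used in \cite{CTSk}.

\begin{prop}
\label{invariance}
The map $I_v$ induces a homomorphism $\CH_0(Y_{K'})\to\Z/2$.
\end{prop}

\begin{proof}
Let $Z\subset Y_{K'}$ be an integral curve, with function field $M$, and let
$z=\dv(m)$ with $m\in M^*$. If $Z$ lies in a fibre of $\pi$, then $\pi_*z=0$.

Otherwise $M$ is a finite extension of $K'(t)$ over which $q$ is isotropic, and
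we can take $f_z=N_{M/K'(t)}(m)$. The algebra $M\otimes_{K'(t)}L_v$ is a product
of finite extensions of $L_v$. By proposition \ref{embedding}(2), each of them
splits $D$. A norm from a finite splitting field is a reduced norm (\cite{GS},
2.6). Hence $f_z$ is a value of $n_D$ over $L_v$, and $\varepsilon_v(f_z)=0$ by
proposition \ref{embedding}(3).
\end{proof}

\section{Rational points}
\label{points}

\subsection{Statement}

\begin{prop}
\label{realisation}
For every $H$ such that $\chi_H$ is not identically zero, there is a point
$p_H\in Y(K)$, lying above a point $t_H\in K$ of the affine line, such that
$$
I_v(p_H)=\varepsilon_v(t-t_H)=\chi_H(v)\qquad\text{for all }v\in\Omega .
$$
\end{prop}

We first find an admissible function with these invariants, and then lower its
degree. Fix $H$, write $\gamma=\gamma_H$, and let $s_1,s_2,s_3$ be as in
\ref{signs}. Define polynomials in $K[t]$ by
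$$
u=\gamma-\varphi,\qquad \ell=s_1s_2s_3+(s_1+s_2+s_3)u,\qquad
m=s_1s_2+s_1s_3+s_2s_3+u .
$$
If $n$ is a square root of $u$ in an extension of $F$, then
\begin{equation}
\label{product}
\ell+mn=(s_1+n)(s_2+n)(s_3+n).
\end{equation}
Multiply this by the same identity for $-n$. Since $s_i^2-u=\varphi-e_i$, we get
\begin{equation}
\label{pell}
\ell^2-um^2=g(\varphi).
\end{equation}

\subsection{An admissible function}

\begin{lemm}
\label{norm}
There is an element $z\in D$ such that $\Nrd(z)=um^2$.
\end{lemm}

\begin{proof}
Consider the form $\Phi=n_D\otimes\langle1,-u\rangle
=\langle1,-x\rangle\otimes\langle1,-b\rangle\otimes\langle1,-u\rangle$ over
$K(t)$. The polynomials $b$ and $u$ are separable and coprime, and $\Phi$ can
have a nonzero second residue only at their factors.

At $t=\pm1$ the residue is similar to
$\langle1,-x\rangle\otimes\langle1,-(\gamma\mp1)\rangle$. This is hyperbolic,
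because $\gamma\mp1$ is a nonzero constant. At a factor of $u$ the residue is
similar to the reduction of $n_D$, which is hyperbolic by proposition
\ref{splitting}.

By Milnor's exact sequence (\cite{Lam}, IX.3.1), the Witt class of $\Phi$ comes
from $K$. It can therefore be computed by setting $t=0$, where $u$ does not
vanish. As $b(0)=-1$ is a square, this class is zero. Hence $u\,n_D\simeq n_D$,
so $n_D$ represents $u$, and also $um^2$.
\end{proof}

Choose such a $z$, with coordinates $z_0,z_1,z_2,z_3\in F$, so that
$\Nrd(z)=z_0^2-xz_1^2-bz_2^2+xbz_3^2$. Put
$$
f=\ell+z_0 .
$$

\begin{lemm}
\label{admissible}
The function $f$ is nonzero and admissible.
\end{lemm}

\begin{proof}
Let $q'=\langle g(\varphi),-x,-b,xb\rangle$. By \eqref{squares}, \eqref{gphi}
and \eqref{diagq} below in the form \eqref{diagq}, we have $q'\simeq b\,q$
over $K[t,1/b]$. By \eqref{pell},
\begin{equation}
\label{factor}
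(\ell+z_0)(\ell-z_0)=q'(1,z_1,z_2,z_3).
\end{equation}
Since $q$ is anisotropic over $F$, this shows that $f\neq0$.

Let $P$ be a polynomial which is not soluble. It does not divide $bR$, and $q'$
is anisotropic modulo $P$. So is its subform $\langle-x,-b,xb\rangle$. Hence
$(x,b)$ is a division algebra over $K[t]/(P)$, and $n_D$ is anisotropic modulo
$P$. As $\Nrd(z)$ is a polynomial, all the $z_i$ are integral at $P$. The right
side of \eqref{factor} is then a unit at $P$, and both factors on the left are
integral. So $f$ is a unit at $P$.
\end{proof}

\begin{lemm}
\label{computation}
We have $\varepsilon_v(f)=\chi_H(v)$ for all $v\in\Omega$.
\end{lemm}

\begin{proof}
We work in $L_v$. We have $u=s_1^2-C$ and $v(s_1)<0$, so $u$ has a square root
$n$ with $n/s_1\equiv1$. By proposition \ref{embedding}(2), $g(\varphi)$ has a
square root in $L_v$. Put $\lambda=\ell+\sqrt{g(\varphi)}$. By \eqref{pell},
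$\lambda(2\ell-\lambda)=um^2\neq0$.

Let $z'\in D\otimes_FL_v$ be any element of reduced norm $um^2$, with first
coordinate $z'_0$. Then
$$
\Nrd(\lambda+z')=\lambda^2+2\lambda z'_0+um^2=2\lambda(\ell+z'_0).
$$
If $\ell+z'_0\neq0$, proposition \ref{embedding}(3) gives
$\varepsilon_v(\ell+z'_0)=\varepsilon_v(\lambda)$. We apply this to $z'=z$ and
to the scalar $z'=mn$, noting that $\ell+mn\neq0$ by \eqref{pell}. With
\eqref{product} we obtain
$$
\varepsilon_v(f)=\varepsilon_v(\ell+mn)=\sum_{i=1}^3\varepsilon_v(s_i+n).
$$

Since $v(\gamma)<0$, each $n/s_i$ is congruent to $1$ or to $-1$. In the first
case $s_i+n$ is $2s_i$ times a principal unit, so $\varepsilon_v(s_i+n)=0$. In
the second case $\varepsilon_v(s_i-n)=0$, so
$$
\varepsilon_v(s_i+n)=\varepsilon_v(s_i^2-n^2)=\varepsilon_v(\varphi-e_i).
$$
The index $i=1$ falls in the first case. The index $i=2$ contributes $0$ in both
cases, as $\varphi+1=2+C$. For $i=3$ we have
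$\varepsilon_v(\varphi-76)=\varepsilon_v(C-75)=1$. Hence $\varepsilon_v(f)=1$ if
and only if $n/s_3\equiv-1$, that is, if and only if $s_1/s_3\equiv-1$.
\end{proof}

\subsection{Lowering the degree}

The following argument is modelled on the classical reduction of zero-cycles on
conic bundles \cite{CTC}.

\begin{lemm}
\label{descent}
Let $f_0\in K[t]$ be monic, squarefree and admissible, of degree $d\geq2$. There
is a monic, squarefree, admissible polynomial $f_1$ of degree less than $d$ such
that $\varepsilon_v(f_1)=\varepsilon_v(f_0)$ for all $v\in\Omega$.
\end{lemm}

\begin{proof}
For each irreducible factor $P$ of $f_0$, choose an isotropic line of $q$ over
$K[t]/(P)$. Let $k=\lfloor(3d+1)/4\rfloor$. The vectors
$w=(w_1,w_3,w_4,w_5)\in K[t]^4$ with $\deg w_1\leq k-1$, and with the other
coordinates of degree at most $k$, form a $K$-vector space of dimension $4k+3$.
Requiring $w$ to lie on the chosen line modulo each $P$ imposes $3d$ linear
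conditions. Since $4k+3>3d$, there is a nonzero solution $w$.

The polynomial $q(w)$ is nonzero, admissible and divisible by $f_0$. By
\eqref{defq} its degree is at most $2k+1$. Write $q(w)/f_0$ as the product of an
element of $K^*$, a square, and a monic squarefree polynomial $f_1$. Then $f_1$
is admissible. As $\varepsilon_v$ vanishes on $K^*$ and on $q(w)$, we have
$\varepsilon_v(f_1)=\varepsilon_v(f_0)$. Finally $\deg f_1\leq2k+1-d$. This
bound equals $1$ for $d=2$ and $2$ for $d=3$, and it is at most $(d+3)/2<d$ for
$d\geq4$.
\end{proof}

\begin{proof}[Proof of proposition \ref{realisation}]
Up to a square and an element of $K^*$, the function $f$ is a monic squarefree
polynomial. By lemmas \ref{admissible} and \ref{computation}, this polynomial is
admissible and has invariants $\chi_H(v)$. By repeated use of lemma
\ref{descent}, we may replace it by one of degree at most $1$. The degree is not
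$0$, because $\chi_H\neq0$. So the polynomial is $t-t_H$ for some $t_H\in K$,
and it is soluble. This means that the fibre of $\pi$ above $t_H$ has a
$K$-point $p_H$.
\end{proof}

\section{Non-finiteness theorems}
\label{theorems}

\subsection{The case of a rational function field}

\begin{theo}
\label{main-rational}
Let $X\subset\PP^5$ be the smooth intersection of two quadrics of section
\ref{varieties}, and let $k$ be any field containing $\Qb$, for instance
$\mathbb{C}$. The points of $X(\Qb(x,y))$ have infinitely many distinct classes
in $\CH_0(X_{k(x,y)})$. In particular, $A_0(X_{k(x,y)})$ and $X(k(x,y))/R$ are
infinite.
\end{theo}

This theorem and the next one both follow from the lemma below.

\begin{lemm}
\label{criterion}
Let $K'$ be a finite extension of $K$ which admits a $K$-embedding into $L_v$
for every $v\in\Omega$. Let $K''$ be an extension of $K$ with a $K$-place to
$K'$. Then $X(K)$ has infinite image in $\CH_0(X_{K''})$.
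\end{lemm}

\begin{proof}
By proposition \ref{invariance}, the $I_v$ define a homomorphism from
$\CH_0(Y_{K'})$ to the group of functions $\Omega\to\Z/2$. It sends the point
$p_H$ of proposition \ref{realisation} to $\chi_H$. By proposition
\ref{many-signs}, $Y(K)$ has infinite image in $\CH_0(Y_{K'})$. By property
\ref{specialisation} its image in $\CH_0(Y_{K''})$ is infinite too. We conclude
by property \ref{birational}.
\end{proof}

\begin{proof}[Proof of theorem \ref{main-rational}]
The identity of $\Qb$ extends to a place from $k$ to $\Qb$. Its Gauss extension
is a $K$-place from $k(x,y)$ to $K$, and we apply lemma \ref{criterion} with
$K'=K$. The last assertion follows, because the difference of two rational
points has degree zero, and $R$-equivalent points are rationally equivalent.
\end{proof}

\subsection{The general case}

\begin{theo}
\label{main-general}
Let $k$ be an algebraically closed field of characteristic zero, and let $K''$
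be a finitely generated extension of $k$ of transcendence degree at least $2$.
There is a smooth intersection of two quadrics $X''\subset\PP^5_{K''}$ such that
$X''(K'')$ has infinite image in $\CH_0(X'')$. In particular, $A_0(X'')$ and
$X''(K'')/R$ are infinite.
\end{theo}

\begin{proof}
We shall embed $K$ into $K''$ in such a way that lemma \ref{criterion} applies,
and take $X''=X_{K''}$.

We first specialise to a surface over $\Qb$. Write $K''=k(V)$, where $V$ is
affine and has an \'etale morphism $(x_1,\dots,x_d):V\to\mathbb{A}^d_k$, with
$d\geq2$. This morphism descends to an \'etale morphism
$\mathcal{V}\to\mathbb{A}^d_\Lambda$, where $\Lambda\subset k$ is a finitely
generated $\Qb$-algebra and $\mathcal{V}$ has geometrically integral fibres over
$\Lambda$. Choose a $\Qb$-homomorphism $\Lambda\to\Qb$, and extend it to a place
from $k$ to $\Qb$, with valuation ring $\mathcal{O}$. Let $V_0$ be the closed
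fibre of $\mathcal{V}_{\mathcal{O}}$. The local ring of
$\mathcal{V}_{\mathcal{O}}$ at the generic point of $V_0$ is a localisation of
an \'etale algebra over the Gauss valuation ring of $k(x_1,\dots,x_d)$. It is
therefore a valuation ring of $K''$, and it gives a place from $K''$ to
$\Qb(V_0)$.

After translating the $x_i$ by elements of $\Qb$, we may assume that they all
vanish at a point $o\in V_0(\Qb)$. Let $S$ be the component through $o$ of the
smooth surface $x_3=\dots=x_d=0$ in $V_0$, and put $K'=\Qb(S)$. The parameters
$x_3,\dots,x_d$ give a place from $\Qb(V_0)$ to $K'$. By composition we obtain a
place from $K''$ to $K'$ which is the identity on $\Qb(x_1,x_2)$.

The field $K'$ is generated over $\Qb(x_1,x_2)$ by an element $\psi$ of
$\mathcal{O}_{S,o}\subset\Qb[[x_1,x_2]]$. The coefficients of $\psi$ lie in a
number field, which has finitely many places above $3$. At each of them $\psi$
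converges near the origin, by the implicit function theorem. So there is an
integer $a$ such that, for every $v\in\Omega$, the series $\psi(3^ax,3^ay)$
converges $v$-adically on the closed unit bidisc.

We identify $K$ with $\Qb(x_1,x_2)\subset K''$ by $x=3^{-a}x_1$ and
$y=3^{-a}x_2$. In $L_v$ the elements $x$ and $y$ have positive valuations
$\alpha$ and $1/2$. The series $\psi(3^ax,3^ay)$ therefore converges in $L_v$,
and its sum is a root of the minimal polynomial of $\psi$ over $K$. Thus $K'$
has a $K$-embedding into every $L_v$, and lemma \ref{criterion} applies.
\end{proof}

\begin{rema}
The proof depends on the fact that $\Qb$ has infinitely many valuations above
$3$, and the numbers $c_H$ do not lie in a fixed number field. Over $k(x,y)$,
with $k$ a number field, the construction supplies only finitely many
invariants. It therefore leaves open the finiteness of $A_0(X)$ for rationally
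connected varieties over fields finitely generated over $\Q$, which is predicted
by Bass's conjecture. It also needs two variables, since the algebra $(x,b)$
must be a division algebra over $L_v$ while $x$ and $b$ have valuations coming
from $K$.
\end{rema}

\begin{thebibliography}{CTSk93}

\bibitem[Bl81]{Bl81}
S.~Bloch, On the Chow groups of certain rational surfaces, \emph{Ann. Sci.
\'Ecole Norm. Sup.} \textbf{14} (1981), 41--59.

\bibitem[BE96]{BE}
S.~Bloch and H.~Esnault, The coniveau filtration and non-divisibility for
algebraic cycles, \emph{Math. Ann.} \textbf{304} (1996), 303--314.

\bibitem[CT83]{CT83}
J.-L.~Colliot-Th\'el\`ene, Hilbert's Theorem 90 for $K_2$, with application to
the Chow groups of rational surfaces, \emph{Invent. Math.} \textbf{71} (1983),
1--20.

\bibitem[CT02]{CT02}
J.-L.~Colliot-Th\'el\`ene, Exposant et indice d'alg\`ebres simples centrales non
ramifi\'ees, with an appendix by O.~Gabber, \emph{Enseign. Math.} \textbf{48}
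(2002), 127--146.

\bibitem[CT11]{CT11}
J.-L.~Colliot-Th\'el\`ene, Vari\'et\'es presque rationnelles, leurs points
rationnels et leurs d\'eg\'en\'erescences, in \emph{Arithmetic geometry},
Lecture Notes in Math. 2009, Springer, 2011, 1--44.

\bibitem[CTC79]{CTC}
J.-L.~Colliot-Th\'el\`ene and D.~Coray, L'\'equivalence rationnelle sur les
points ferm\'es des surfaces rationnelles fibr\'ees en coniques,
\emph{Compositio Math.} \textbf{39} (1979), 301--332.

\bibitem[CGP04]{CGP}
J.-L.~Colliot-Th\'el\`ene, P.~Gille and R.~Parimala, Arithmetic of linear
algebraic groups over 2-dimensional geometric fields, \emph{Duke Math. J.}
\textbf{121} (2004), 285--341.

\bibitem[CTSk93]{CTSk}
J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, Groupe de Chow des
z\'ero-cycles sur les fibr\'es en quadriques, \emph{$K$-Theory} \textbf{7}
(1993), 477--500.

\bibitem[Ful98]{Ful}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

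\bibitem[GS06]{GS}
P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology},
Cambridge University Press, 2006.

\bibitem[Ko99]{Ko99}
J.~Koll\'ar, Rationally connected varieties over local fields, \emph{Ann. of
Math.} \textbf{150} (1999), 357--367.

\bibitem[Ko04]{Ko04}
J.~Koll\'ar, Specialization of zero cycles, \emph{Publ. Res. Inst. Math. Sci.}
\textbf{40} (2004), 689--708.

\bibitem[Lam05]{Lam}
T.~Y.~Lam, \emph{Introduction to quadratic forms over fields}, Amer. Math. Soc.,
2005.

\bibitem[No89]{No89}
M.~V.~Nori, Cycles on the generic abelian threefold, \emph{Proc. Indian Acad.
Sci. Math. Sci.} \textbf{99} (1989), 191--196.

\bibitem[PS95]{PS}
R.~Parimala and V.~Suresh, Zero-cycles on quadric fibrations: finiteness
theorems and the cycle map, \emph{Invent. Math.} \textbf{122} (1995), 83--117.

\bibitem[Re72]{Reid}
M.~Reid, \emph{The complete intersection of two or more quadrics}, thesis,
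Cambridge, 1972.

\bibitem[Sca23]{Sca}
F.~Scavia, Varieties over $\Qb$ with infinite Chow groups modulo almost all
primes, arXiv:2307.05729.

\bibitem[Sch02]{Sch02}
C.~Schoen, Complex varieties for which the Chow group mod $n$ is not finite,
\emph{J. Algebraic Geom.} \textbf{11} (2002), 41--100.

\bibitem[Sil86]{Sil86}
J.~H.~Silverman, \emph{The arithmetic of elliptic curves}, Springer, 1986.

\bibitem[Sil94]{Sil94}
J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves},
Springer, 1994.

\bibitem[SZ12]{SZ}
A.~N.~Skorobogatov and Yu.~G.~Zarhin, The Brauer group of Kummer surfaces and
torsion of elliptic curves, \emph{J. Reine Angew. Math.} \textbf{666} (2012),
115--140.

\bibitem[To16]{To16}
B.~Totaro, Complex varieties with infinite Chow groups modulo 2, \emph{Ann. of
Math.} \textbf{183} (2016), 363--375.

\end{thebibliography}

\end{document}
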